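\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eqdef}{\overset{\mathrm{def}}{=}}

\begin{document}

\title[Completeness and cosmic no-hair in $\T^2$ symmetry]{Future completeness and cosmic no-hair for the $\T^2$-symmetric Einstein-Vlasov-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vlasov equation, Einstein-Maxwell equations, geodesic completeness, cosmic no-hair conjecture.}
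\subjclass[2020]{Primary 35Q76, 35Q83, 83C05, and 83F05.}

\begin{abstract}
A universe that expands forever is expected to be geodesically complete to the future and, if the cosmological constant $\Lambda$ is positive, to look like de Sitter space to every late observer. We prove both statements for the \textit{Einstein-Vlasov-Maxwell} system on the three-torus with $\T^2$ symmetry. The data are given on a slice of constant orbit area, with no restriction on their size, their twist, or the charges of the particles. For every $\Lambda\ge0$ the solution is global and future causally geodesically complete. For $\Lambda>0$ the rescaled geometry converges exponentially with all its derivatives. This removes the Gowdy assumption from the no-hair theorem of Andr\'easson and Ringstr\"om and extends that theorem to plasmas. The vacuum equations are included. We estimate the fields by the energy flux through light rays, as in the theory of magnetic confinement, and we trap the expansion of the orbits between two explicit barriers.
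\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This paper concerns the late-time behavior of a self-gravitating collisionless plasma in an expanding universe. We address two questions. The first is whether freely falling observers and light rays exist forever. The second is the \textit{cosmic no-hair conjecture} \cite{GH}, which predicts that a positive cosmological constant makes the universe seen by each observer approach de Sitter space.

The conjecture was proved by Wald \cite{Wald} for homogeneous models other than Bianchi type IX. For perturbative results without symmetry we refer to Friedrich \cite{Fr} and Ringstr\"om \cite{Rbook}. The standard test class for large inhomogeneous data consists of the spacetimes on $\T^3$ with a $\T^2$ of isometries. Such a spacetime is called \textit{Gowdy} if the planes orthogonal to the orbits are integrable. The obstruction to integrability is called the \textit{twist}. In vacuum and for uncharged Vlasov matter, the area of the orbits is a global time function that tends to infinity \cite{BCIM,ARW,Sm}. This implies future inextendibility \cite{DR}, but it does not say that a geodesic has infinite length.

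For $\Lambda=0$, Ringstr\"om proved future completeness of Gowdy spacetimes in vacuum \cite{R04} and with a Maxwell field \cite{R13}; see also \cite{LS1}. With twist the dynamics are different \cite{R15,BIL}. There LeFloch and Smulevici \cite{LS2} obtained completeness for polarized vacuum solutions that start close to their asymptotic regime. Weak solutions with fluid matter and the same symmetry are studied in \cite{LL}.

For $\Lambda>0$, Tchapnda and Rendall \cite{TR} treated Vlasov matter in plane and hyperbolic symmetry. Andr\'easson and Ringstr\"om \cite{AR} proved the no-hair conjecture for the Gowdy symmetric Einstein-Vlasov system. For general $\T^2$ symmetry their theorem is conditional: it assumes an asymptotic property of the lapse, called $\lambda$-asymptotics. Radermacher's result for scalar fields \cite{Ra} has a restriction of the same kind. Creminelli, Hershkovits, Senatore, and Vasy \cite{CHSV} used mean curvature flow to prove a no-hair theorem for general matter and two-dimensional orbits. Their notion of convergence is weaker, with the matter controlled in integral norms.

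To our knowledge, future completeness and the no-hair conjecture in the sense of \cite{AR} have remained open for general $\T^2$-symmetric data, even in vacuum. We prove both, and we allow any finite number of charged species and an arbitrary invariant electromagnetic field.

Our starting point is the work of Jang, Strain, and Wong \cite{JSW} on magnetic confinement in an annulus, which builds on \cite{GS,NNS}. Their argument depends on the order of the estimates. The Poynting identity bounds the energy that crosses a light ray. This flux dominates the transverse current. The null components of the field are therefore bounded pointwise, with no information on the particle momenta or on the applied magnetic field. Only then are the trajectories studied, through the momentum associated with the symmetry. In this way no circular dependence between fields and particles arises.

The same order can be kept when gravity is present. There is a Poynting identity whose flux dominates every source in the field equations, including the twist. The most dangerous part of the gravitational force on a particle is itself the energy flux through its world line. This gives global existence. If the flux decays, the same inequalities give pointwise decay of all fields and velocities.

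The remaining difficulty is that the twist acts as a negative pressure, which might accelerate the expansion without limit. We exclude this by writing the constraints on the level sets of the distance from the initial slice. The Raychaudhuri inequality bounds their mean curvature from above. This bound alone confines the null expansions of the orbits to an explicit interval, whose length controls the local energy. The estimate of null expansions by mean curvature goes back to Malec and \'O Murchadha \cite{MO}, and Rendall \cite{Re} used it for toroidal orbits. The combination of an upper bound on the mean curvature with the constraints also underlies \cite{Wald,CHSV}.

\subsection{The \textit{Einstein-Vlasov-Maxwell} system}
Consider finitely many species of massive particles, with mass distributions $f_j\ge0$ and charge-to-mass ratios $\varepsilon_j\in\R$. In an orthonormal frame, a four-velocity has components $(v^0,v)$ with $v=(v_1,v_2,v_3)$ and $v^0=\sqrt{1+|v|^2}$. Each $f_j$ is constant along the world lines with acceleration $\varepsilon_jF^\alpha{}_\beta v^\beta$. The field equations are
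\begin{equation}\label{EVM}
\begin{gathered}
\mathrm{Ric}-\tfrac12Rg+\Lambda g=T,\qquad dF=0,\qquad
\nabla_\beta F^{\alpha\beta}=\sum_j\varepsilon_j\int v^\alpha f_j\frac{dv}{v^0},\\
T^{\alpha\beta}=\sum_j\int v^\alpha v^\beta f_j\frac{dv}{v^0}
+F^{\alpha\gamma}F^\beta{}_\gamma-\tfrac14g^{\alpha\beta}F^{\gamma\delta}F_{\gamma\delta},
\end{gathered}
\end{equation}
where $\Lambda\ge0$. We use the logarithm of the orbit area as time, and write
\begin{equation}\label{metric}
g=n^2(-dt^2+a^2d\theta^2)+e^{t+2\phi}(\sigma^1+Q\sigma^2)^2+e^{t-2\phi}(\sigma^2)^2,
\qquad \sigma^i=dx^i+\beta^id\theta .
\end{equation}
Here $\theta\in\R/\mathbb Z$, the point $x$ lies in the quotient $\T^2$ of $\R^2$ by a lattice, and no unknown depends on $x$. Let $e_0,\dots,e_3$ be the frame dual to the orthonormal coframe displayed in \eqref{metric}. Let $\bar g$ and $K=\frac1{2n}\partial_t\bar g$ be the fundamental forms of the slices, and let $E$ and $B$ be the electric and magnetic fields.

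Put $D_0\eqdef\partial_t$ and $D_1\eqdef a^{-1}\partial_\theta$. We use the complex variables
\begin{gather*}
w_\alpha\eqdef D_\alpha\phi+\tfrac i2e^{2\phi}D_\alpha Q\quad(\alpha=0,1),\qquad k\eqdef n(K_{12}+iK_{13}),\\
P_0\eqdef n(E_2+iE_3),\qquad P_1\eqdef in(B_2+iB_3),\qquad L\eqdef n(E_1+iB_1).
\end{gather*}
The twist is $k$, and $\partial_t\beta^i\,\partial_{x^i}=2na(\re k\;e_2+\im k\;e_3)$. We write $D_\pm=D_0\pm D_1$, $w_\pm=w_0\pm w_1$, $P_\pm=P_0\pm P_1$, $L_+=L$, and $L_-=\bar L$. For the particles we set
\[
\hat v\eqdef\frac{v_1}{v^0},\qquad\zeta\eqdef v_2+iv_3,\qquad\mu^2\eqdef(v^0)^2-v_1^2,\qquad
\av\psi\eqdef n^2\sum_j\int\psi f_j\frac{dv}{v^0},
\]
and $\varepsilon$ stands for $\varepsilon_j$ inside a bracket. Finally, define $b$, $\kappa$, the energy density $\rho$, and the energy current $m$ by
\begin{equation}\label{rho}
\begin{gathered}
b\eqdef\Lambda n^2+|k|^2+\tfrac12|L|^2,\qquad\kappa\eqdef2b+\av{\mu^2},\\
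\rho\mp m\eqdef|w_\pm|^2+\tfrac12|P_\pm|^2+b+\av{v^0(v^0\mp v_1)} .
\end{gathered}
\end{equation}
Then \eqref{EVM} gives
\begin{gather}
D_0\ln a=\kappa-1,\qquad D_0\ln n=\rho-\kappa+\tfrac34,\qquad D_1\ln n=-m,\label{an}\\
(\cD_\mp+\kappa-\tfrac12)w_\pm=-\tfrac12w_\mp+k^2-\tfrac12P_+P_-+\tfrac12\av{\zeta^2},\label{w}\\
(\cD_\mp+\kappa-\tfrac12)P_\pm=w_\pm\bar P_\mp+2L_\pm k-\av{\varepsilon\zeta},\label{P}\\
\cD_\pm k=(D_\pm\ln n-\tfrac32)k-w_\pm\bar k-L_\mp P_\pm\mp\av{(v^0\mp v_1)\zeta},\label{k}\\
D_\pm L=(D_\pm\ln n-1)L\pm\av{\varepsilon(v^0\mp v_1)}.\label{L}
\end{gather}
Here $\cD_\alpha=D_\alpha+2i\im w_\alpha$ when acting on $w$, and $\cD_\alpha=D_\alpha+i\im w_\alpha$ when acting on $P$ or $k$. The added terms are rotations, so they do not affect absolute values.

The Vlasov equation is $\cT f_j=0$, where $\cT\eqdef D_0+\hat vD_1+\Gamma\cdot\nabla_v$. With a prime denoting $d/dt$, the characteristic equations $v'=\Gamma$ are
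\begin{equation}\label{char}
\begin{split}
v_1'&=mv^0-(\rho-\tfrac14)v_1-2\re(\bar k\zeta)+\frac{\re(w_1\bar\zeta^2)}{v^0}
+\varepsilon\Big(\re L-\frac{\re(\bar\zeta P_1)}{v^0}\Big),\\
\zeta'&=-\tfrac12\zeta-(w_0+\hat vw_1)\bar\zeta-i\zeta\im\Big(w_0+\hat vw_1+\frac{\varepsilon L}{v^0}\Big)+\varepsilon(P_0+\hat vP_1).
\end{split}
\end{equation}
Causal geodesics satisfy \eqref{char} with $\varepsilon=0$, and with $v^0=|v|$ in the null case. The derivation of \eqref{an}--\eqref{char} is recorded in the appendix.

\subsection{Initial conditions}
We prescribe data of any size on $\Sigma_0=\{t=0\}$.

\begin{hypothesis}\label{hyp}
The data are smooth and $\T^2$-invariant, and they satisfy the Einstein and Maxwell constraints. Each $f_j(0)$ is non-negative and compactly supported. All orbits in $\Sigma_0$ have the same area, and the trace of $K$ over each orbit is positive.
\end{hypothesis}

We use the classical local theory \cite{CB,BCB}: smooth data satisfying the constraints have a smooth globally hyperbolic development, which is locally unique up to isometry and hence inherits their symmetries. Under Hypothesis \ref{hyp} the area has timelike gradient near $\Sigma_0$. Transporting coordinates along this gradient gives \eqref{metric} for a short time.

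\begin{remark}
Without a Maxwell field, the last sentence of Hypothesis \ref{hyp} is no restriction. After a choice of time orientation, every non-flat maximal development of $\T^2$-symmetric vacuum or Einstein-Vlasov data on $\T^3$ contains such a slice \cite{BCIM,ARW,Sm}.
\end{remark}

\subsection{Two moving barriers}
Let $\tau(p)$ be the Lorentzian distance from $\Sigma_0$ to $p$, and put $h\eqdef\sqrt{\Lambda/3}$. We define
\begin{equation}\label{barriers}
\chi_*(\tau)\eqdef2h\tanh\frac{h\tau}2,\qquad\chi^*(\tau)\eqdef2h\coth\frac{h\tau}2,\qquad
\delta(\tau)\eqdef\chi^*-\chi_*=\frac{4h}{\sinh h\tau}.
\end{equation}
For $\Lambda=0$ this means $\chi_*=0$ and $\chi^*=\delta=4/\tau$. We will show that the expansion rate $1/n$ of the orbits stays between $\chi_*$ and $\chi^*$. The barriers do not depend on the data, so their use requires no previous estimate of the twist or of the fields.

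\subsection{Main results}
The first theorem gives a global solution.

\begin{theorem}[Global well-posedness]\label{thm1}
Let $\Lambda\ge0$ and assume Hypothesis \ref{hyp}. Then \eqref{EVM} has a unique smooth solution of the form \eqref{metric} on $[0,\infty)\times\T^3$ with the given data. The velocity supports of the $f_j$ are bounded on bounded time intervals.
\end{theorem}

The next two theorems answer the questions raised above.

\begin{theorem}[Future completeness]\label{thm2}
For every $\Lambda\ge0$, all causal geodesics of the solution in Theorem \ref{thm1} are complete to the future.
\end{theorem}

\begin{theorem}[Cosmic no-hair]\label{thm3}
Let $\Lambda>0$ and consider the solution in Theorem \ref{thm1}. There is a smooth Riemannian metric $g_\infty$ on $\T^3$ such that, for every $N$,
\begin{equation}\label{nohair}
\|e^{-t}\bar g-g_\infty\|_{C^N}+\|e^{-t}K-hg_\infty\|_{C^N}+\|n-\tfrac1{2h}\|_{C^N}\le C_Ne^{-t/2}.
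\end{equation}
Moreover $|v|\le Ce^{-t/2}$ on the supports of the $f_j$, and the frame components of $T$ are $O(e^{-3t/2})$ uniformly.

Given a future inextendible causal curve, there are affine coordinates $z$ on a ball in $\T^3$ such that, at late times, the past of the curve lies in $\{|z|\le Ce^{-t/2}\}$. On this set, $\bar g$ and $K$ differ from the fundamental forms of the slices of the de Sitter metric $-(2h)^{-2}dt^2+e^t|dz|^2$ by $O(e^{-t/2})$, in every $C^N$ norm defined by $e^t|dz|^2$.
\end{theorem}

\begin{remark}
The last assertion is the form of the conjecture used in \cite{AR}. For uncharged matter and $F=0$, Theorem \ref{thm1} is known \cite{ARW,Sm}. Theorem \ref{thm2} implies that $[0,\infty)\times\T^3$ is the whole future of $\Sigma_0$ in the maximal development, since every point of that future lies on a timelike geodesic from $\Sigma_0$. For $\Lambda=0$ we make no claim about the asymptotic shape of the metric.
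\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:fields} bounds the fields and the velocities by the energy flux. Section \ref{sec:der} estimates derivatives and proves Theorem \ref{thm1}. Section \ref{sec:conf} confines the expansion between the barriers \eqref{barriers}. Section \ref{sec:zero} proves Theorem \ref{thm2} for $\Lambda=0$. Section \ref{sec:pos} proves Theorem \ref{thm3} and the remaining case of Theorem \ref{thm2}.

\section{A priori estimates for the self-consistent fields}\label{sec:fields}
In this section and the next we consider a smooth solution on $[0,t_*)$ with $t_*<\infty$. Constants may depend on $t_*$ and on the data. We lift $\theta$ to $\R$. A curve $\theta(t)$ is called causal if $\hat v\eqdef a\theta'$ satisfies $|\hat v|\le1$. The integral curves of $D_\pm$ are the light rays, for which $\hat v=\pm1$.

\subsection{Estimates of the energy flux}
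All estimates in this section come from the following lemma.

\begin{lemma}\label{flux}
Along every causal curve, and for $0\le t_1\le t_2<t_*$,
\[
\Big|\int_{t_1}^{t_2}(\hat v\rho-m)\,dt\Big|\le C.
\]
In particular, $\int(\rho\mp m)\,dt\le C$ along the integral curves of $D_\pm$.
\end{lemma}

Its proof uses a gravitational version of the Poynting identity.

\begin{lemma}\label{poynting}
We have
\begin{equation}\label{energy}
\partial_t(a\rho)+\partial_\theta m=-aS,\qquad S\eqdef\re(w_+\bar w_-)+\tfrac14\kappa+p_\perp,
\end{equation}
where $p_\perp\eqdef2|k|^2+\frac12|L|^2+\frac12\av{|\zeta|^2}-\Lambda n^2$.
\end{lemma}

\begin{proof}
Put $\rho_w=|w_0|^2+|w_1|^2$, $m_w=-2\re(w_0\bar w_1)$, $r=\rho-\rho_w$, and $\Pi=k^2-\frac12P_+P_-+\frac12\av{\zeta^2}$. Multiplying \eqref{w} by $\bar w_\pm$, taking real parts, and adding gives
\[
(D_0+\kappa-1)\rho_w+D_1m_w=-\kappa\rho_w-\re(w_+\bar w_-)+2\re(\bar w_0\Pi).
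\]
Next multiply the energy component of $\operatorname{div}(T-\Lambda g)=0$ by $n^3$, and add the equation for $D_0|k|^2$ given by \eqref{k}. The terms containing $T^{12}$ and $T^{13}$ cancel, and we obtain
\[
D_0r+D_1(m-m_w)=(2D_0\ln n-1)r-(\rho-\tfrac14)(2r-\kappa)-p_\perp-2\re(\bar w_0\Pi).
\]
By \eqref{an}, this is the same as
\[
(D_0+\kappa-1)r+D_1(m-m_w)=\kappa\rho_w-\tfrac14\kappa-p_\perp-2\re(\bar w_0\Pi).
\]
The first and the last identities add up to \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flux}]
Since $|S|\le C\rho$, Gr\"onwall's inequality gives $\int_0^1a\rho\,d\theta\le C$. Since $\kappa\ge0$, \eqref{an} gives $a\ge1/C$. Hence $\int_0^1|m|\,d\theta\le C$, and the curve meets a bounded number of periods. We may assume $\theta(t_1)\in[0,1]$. For $\theta_0\in[0,1]$,
\[
\frac d{dt}\int_{\theta_0}^{\theta(t)}a\rho\,d\theta=(\hat v\rho-m)(t,\theta(t))+m(t,\theta_0)-\int_{\theta_0}^{\theta(t)}aS\,d\theta .
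\]
Integrate in $t$ and average over $\theta_0$.
\end{proof}

\subsection{Estimates of the fields}
Put $\tilde\rho\eqdef\rho-\Lambda n^2$. Since $1\le\mu\le v^0$ and $\mu^2\le2v^0(v^0\mp v_1)$, the definition \eqref{rho} gives
\begin{equation}\label{dominate}
|w_\pm|^2,\ |P_\pm|^2,\ |k|^2,\ |L|^2,\ \av{\mu^2},\ \av{\mu(v^0\mp v_1)}\ \le\ 2(\tilde\rho\mp m).
\end{equation}
In particular, the transverse current $\av{\varepsilon\zeta}$ and the transverse stress $\av{\zeta^2}$ are dominated by the flux through either family of rays. For the current, this is the observation used in \cite{JSW}. With $X_\pm\eqdef|w_\pm|+|P_\pm|$, equations \eqref{w} and \eqref{P} now imply
\begin{equation}\label{X}
D_\mp X_\pm\le(\tfrac12-\kappa)X_\pm+C(\tilde\rho\pm m)^{1/2}(1+X_\pm)+C(\tilde\rho\pm m).
\end{equation}
The constant in \eqref{X} depends only on $\max_j|\varepsilon_j|$.

\begin{proposition}\label{fields}
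The functions $\ln n$, $w_\pm$, $P_\pm$, $k$, and $L$ are bounded on $[0,t_*)$.
\end{proposition}

\begin{proof}
By Lemma \ref{flux}, $\rho\pm m$ has bounded integral along the integral curves of $D_\mp$. Thus \eqref{X} bounds $X_\pm$. By \eqref{an}, \eqref{k}, \eqref{L}, and \eqref{dominate},
\[
|D_+\ln n|\le C(1+\rho-m),\qquad D_+(|k|+|L|)\le C(1+\rho-m)(1+|k|+|L|).
\]
We integrate these inequalities in the same way.
\end{proof}

\subsection{Bounds for the velocity support}
Let $M(t)$ be the largest value of $|v|$ on the supports of the $f_j(t)$, with $M=0$ if there are no particles. Put $X(t)\eqdef\sup_\theta(X_++X_-+|k|+|L|)$. Define the rapidity $y$ of a massive particle by $\hat v=\tanh y$, so that $v_1=\mu\sinh y$ and $y'=v_1'/v^0-\hat v\mu'/\mu$. Then \eqref{char} gives
\begin{equation}\label{particle}
|\zeta|'\le(-\tfrac12+X)|\zeta|+CX,\qquad y'=\tfrac14\hat v-(\hat v\rho-m)+O(X+|\zeta|^2),
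\end{equation}
again with constants depending only on $\max_j|\varepsilon_j|$. The longitudinal magnetic field only rotates $\zeta$.

\begin{lemma}\label{velocity}
Velocities of massive particles that start in a bounded set remain uniformly bounded on $[0,t_*)$. In particular $M$, $\rho$, $\kappa$, and $\ln a$ are bounded.
\end{lemma}

\begin{proof}
Proposition \ref{fields} and the first part of \eqref{particle} bound $\zeta$. The second part and Lemma \ref{flux} then bound $y$. Since each $f_j$ is constant along characteristics, $\rho$ and $\kappa$ are bounded. The bound for $\ln a$ follows from \eqref{an}.
\end{proof}

\section{Estimates for the derivatives}\label{sec:der}

\subsection{Derivatives of the fields}
Equations \eqref{an}, \eqref{k}, and \eqref{L} already bound $D_1n$, $D_1k$, and $D_1L$. For $U_\pm\eqdef(w_\pm,P_\pm)$ we split $D_1$ into derivatives along light rays and along particle paths, as in \cite{GS,JSW}.

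\begin{lemma}\label{dU}
The functions $D_1U_\pm$ are bounded on $[0,t_*)$.
\end{lemma}

\begin{proof}
For a smooth function $\psi(v)$, possibly depending on the species, put $I[\psi]=\sum_j\int\psi f_j\,dv$ and $\psi^\pm=\psi/(1\pm\hat v)$. The Vlasov equation gives
\begin{equation}\label{split}
\pm D_1I[\psi]=-D_\mp I[\psi^\pm]+I[\operatorname{div}_v(\psi^\pm\Gamma)].
\end{equation}
Equations \eqref{w} and \eqref{P} have the form
\[
D_\mp U_\pm=\Phi_\pm+\sum_l\Psi_{\pm,l}\,I[\psi_l],
\]
where the sum is finite, $\Phi_\pm$ is a polynomial in $U_+,U_-,k,L,n$ and their conjugates, and $\Psi_{\pm,l}$ is a polynomial in $U_\pm$ and $n$ only. Thus $D_\mp\Psi_{\pm,l}$ is bounded. Set
\[
V_\pm\eqdef D_1U_\pm\pm\sum_l\Psi_{\pm,l}\,I[\psi_l^\pm].
\]
Using $[D_0,D_1]=(1-\kappa)D_1$ and \eqref{split}, we find
\begin{multline}\label{V}
D_\mp V_\pm=(1-\kappa)D_1U_\pm+D_1\Phi_\pm\\
+\sum_l\Big((D_1\Psi_{\pm,l})I[\psi_l]\pm(D_\mp\Psi_{\pm,l})I[\psi_l^\pm]\pm\Psi_{\pm,l}I[\operatorname{div}_v(\psi_l^\pm\Gamma)]\Big).
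\end{multline}
By Lemma \ref{velocity}, the right side is $O(1+|V_+|+|V_-|)$. Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{Derivatives of $f$}
Differentiating the Vlasov equation produces $D_1\rho$ and $D_1m$. We remove them with \eqref{energy}. A cancellation of this type was used by Rein and Rendall \cite{RR}.

\begin{lemma}\label{df}
The functions $D_1f_j$ and $\nabla_vf_j$ are bounded on $[0,t_*)$.
\end{lemma}

\begin{proof}
Let $Y=v^0\partial_{v_1}$ and write $\Gamma\cdot\nabla_v=(m-\hat v\rho)Y+\Gamma^\flat\cdot\nabla_v$. The vector $\Gamma^\flat$ is an affine function of $U_\pm,k,L$ and their conjugates, with coefficients smooth in $v$. By \eqref{energy},
\[
\hat vD_1\rho-D_1m=\cT\rho+(\kappa-1)\rho+S.
\]
Therefore the vector field $Z\eqdef D_1-(\rho-\frac34)Y$ satisfies the first of the identities
\begin{equation}\label{comm}
\begin{split}
[\cT,Z]&=(1-\kappa)D_1+\big((\kappa-1)\rho+S\big)Y-(D_1\Gamma^\flat)\cdot\nabla_v-(\rho-\tfrac34)[\cT,Y],\\
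[\cT,\partial_{v_i}]&=-(\partial_{v_i}\hat v)D_1-(\partial_{v_i}\Gamma)\cdot\nabla_v .
\end{split}
\end{equation}
The constant $\frac34$ is chosen for use in Section \ref{sec:pos}. By Lemma \ref{dU}, both commutators are combinations of $Z$ and $\nabla_v$ with coefficients bounded on the support of $f_j$. We integrate the resulting linear system for $(Zf_j,\nabla_vf_j)$ along characteristics.
\end{proof}

\subsection{Global wellposedness: Proof of Theorem \ref{thm1}}
Suppose that the maximal time of existence $t_*$ is finite. The preceding lemmas, together with $\partial_t\partial_\theta\ln a=\partial_\theta\kappa$, bound the first derivatives of $\ln a,\ln n,k,L,U_\pm,f_j$. Each of these unknowns satisfies a transport equation along $D_0$, $D_\mp$, or $\cT$. The coefficients and sources are smooth functions of $v$, of the fields, and of moments of the $f_j$.

Differentiate these equations $N\ge2$ times in $(\theta,v)$. Apart from the transport terms, derivatives of order $N$ occur linearly, with coefficients that contain derivatives of order at most one. All other terms contain only derivatives of order less than $N$. Induction and Gr\"onwall's inequality therefore bound all derivatives in $(\theta,v)$. The equations then bound the time derivatives. The functions $\phi,Q,\beta^i$ are recovered by integrating $w_0$ and $k$ in time.

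Thus the solution extends smoothly to $t=t_*$, where it again satisfies Hypothesis \ref{hyp}. The local theory continues it, which is a contradiction. Uniqueness also follows from the local theory, since the coordinates in \eqref{metric} are determined by those on $\Sigma_0$. \qed

\section{Confinement of the expansion for all time}\label{sec:conf}
From now on the solution is global and constants do not depend on time. Causal curves have bounded coordinate speed on bounded time intervals, so the slices of constant $t$ are Cauchy hypersurfaces. We use the following standard facts \cite{ON}. The function $\tau$ is continuous and invariant. Each point $p$ with $t(p)>0$ is joined to $\Sigma_0$ by a \textit{maximizing geodesic}, which has length $\tau(p)$, is normal to $\Sigma_0$, and has no focal point before $p$. Its initial segments are also maximizing. By \eqref{char}, it has $\zeta=0$.

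Consider an invariant spacelike graph $t=\mathsf t(\theta)$. Define $y$ by $d\mathsf t/d\theta=a\tanh y$. The future unit normal is $\cosh y\,e_0+\sinh y\,e_1$, and the arclength $l$ orthogonal to the orbits satisfies $dl=na\,d\theta/\cosh y$. The null expansions of the orbits are
\[
\chi_\pm\eqdef\frac{e^{\pm y}}n,\qquad\text{and}\qquad\frac d{dl}=\tfrac12(\chi_+D_+-\chi_-D_-).
\]
We measure the energy on the graph by
\begin{equation}\label{q}
\begin{split}
q_\pm&\eqdef\chi_\pm^2N_\pm+n^{-2}\big(|k|^2+\tfrac12|L|^2+\tfrac12\av{\mu^2}\big),\\
N_\pm&\eqdef\rho\mp m-\tfrac12\kappa=|w_\pm|^2+\tfrac12|P_\pm|^2+\tfrac12\av{(v^0\mp v_1)^2}.
\end{split}
\end{equation}
We also put $\xi\eqdef(|k|+|L|)/n$ and $\Sigma_c\eqdef\{\tau=c\}$.

\begin{proposition}\label{conf}
For every $c>0$ the set $\{\tau\le c\}$ is compact, and $\Sigma_c$ is a spacelike Lipschitz graph. Furthermore:
\begin{enumerate}
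\item On $\Sigma_c$, the functions $\chi_\pm$ and $1/n$ take values in $[\chi_*(c),\chi^*(c)]$.
\item Along each maximizing geodesic, $\chi_*(\tau)\le dt/d\tau\le\chi^*(\tau)$.
\item If $J$ is an arc of length $1/\chi^*(c)$ in the lift of $\Sigma_c$ to $\theta\in\R$, then $\int_Jq_\pm\,dl\le2\delta(c)$.
\item We have $\xi^2\le C\chi^*(\tau)\delta(\tau)$.
\end{enumerate}
\end{proposition}

Before proving the proposition, we establish an identity for smooth graphs and then pass to the level sets, which may have corners.

\begin{lemma}\label{riccati}
The mean curvature $H$ of a smooth invariant spacelike graph satisfies
\begin{gather}
H=\frac{dy}{dl}+\frac{(\rho+\frac34)\cosh y-m\sinh y}n,\label{H}\\
\pm\frac{d\chi_\pm}{dl}+q_\pm=H\chi_\pm-\tfrac34\chi_\pm^2-\Lambda.\label{ric}
\end{gather}
\end{lemma}

\begin{proof}
The volume density is $n^2ae^t$. So \eqref{an} gives $\operatorname{div}e_0=(\rho+\frac34)/n$ and $\operatorname{div}e_1=-m/n$, and \eqref{H} follows. Also
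\[
n\frac{d\ln n}{dl}=(\rho-\kappa+\tfrac34)\sinh y-m\cosh y.
\]
Hence
\[
\pm\frac{d\ln\chi_\pm}{dl}=\frac{dy}{dl}\mp\frac{d\ln n}{dl}=H-(\tfrac34+N_\pm)\chi_\pm-\tfrac12\kappa\chi_\mp .
\]
Multiply by $\chi_\pm$ and use $\chi_+\chi_-=n^{-2}$.
\end{proof}

\begin{lemma}\label{level}
Suppose that $c>0$ and that $\{\tau\le c\}$ is compact. Then $\Sigma_c$ is a spacelike Lipschitz graph on which $y$ has bounded variation, and
\begin{equation}\label{measure}
\pm d\chi_\pm+q_\pm\,dl\le\tfrac34\big(\chi_\pm-\chi_*(c)\big)\big(\chi^*(c)-\chi_\pm\big)\,dl
\end{equation}
in the sense of measures. The final rapidity of any maximizing geodesic ending at $p\in\Sigma_c$ lies between the one-sided limits of $y$ at $p$.
\end{lemma}

\begin{proof}
Since $\tau$ is continuous and strictly increasing in $t$, the set $\Sigma_c$ is a continuous periodic graph $t=\mathsf t_c(\theta)$. We construct smooth supporting graphs by the usual barrier argument of comparison geometry.

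Let $\gamma$ be a maximizing geodesic from the orbit $(0,\theta_0)$ to $p\in\Sigma_c$. Near that orbit, replace $\Sigma_0$ by $\Sigma'=\{t=(\theta-\theta_0)^2\}$. The second variation of length for curves from $\Sigma_0$ to $p$ is non-positive. Passing to $\Sigma'$ subtracts a positive multiple of the square of the initial variation of $\theta$. A null vector of the new form would thus be a $\Sigma_0$-Jacobi field that vanishes at $p$ and is initially tangent to the orbit. Such a Jacobi field is the restriction of a generator of the $\T^2$ action, so it vanishes at $p$ only if it is zero. Hence $\Sigma'$ has no focal point along $\gamma$, including at $p$.

Following the normal geodesics of $\Sigma'$ for a time $c$, we obtain a smooth invariant graph through $p$ that is orthogonal to $\gamma$. It lies in $\{\tau\ge c\}$, because $\Sigma'$ lies to the future of $\Sigma_0$. So it touches $\mathsf t_c$ from above. For a unit timelike vector $\nu$, \eqref{EVM} gives $\mathrm{Ric}(\nu,\nu)\ge-\Lambda$. The Raychaudhuri inequality $\dot H\le\Lambda-\frac13H^2$ then shows that the mean curvature of the supporting graph at $p$ is at most
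\[
3h\coth hc=\tfrac34\big(\chi_*(c)+\chi^*(c)\big),
\]
which is read as $3/c$ if $\Lambda=0$.

The final rapidities of these geodesics are uniformly bounded, by Lemma \ref{velocity}. By \eqref{H}, the second derivatives of the supporting graphs at their contact points are uniformly bounded above. Consequently $\mathsf t_c-A\theta^2$ is concave for some $A=A(c)$, and $|d\mathsf t_c/d\theta|/a$ stays away from $1$. It follows that $y$ has bounded variation and that the singular parts of $dy$ and of $\pm d\chi_\pm$ are non-positive. The slope of a supporting graph lies between the one-sided slopes of $\mathsf t_c$, which proves the last assertion of the lemma.

At almost every point, $\mathsf t_c$ is twice differentiable and its second derivative is at most that of the supporting graph. There \eqref{ric} holds with $H\le\frac34(\chi_*+\chi^*)$. Since $\chi_\pm>0$ and $\Lambda=\frac34\chi_*\chi^*$, we obtain \eqref{measure}.
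\end{proof}

\begin{proof}[Proof of Proposition \ref{conf}]
Suppose first that $\{\tau\le c\}$ is compact. The right side of \eqref{measure} is negative when $\chi_\pm\notin[\chi_*,\chi^*]$. If a one-sided limit of $\chi_+$ exceeded $\chi^*$, then $\chi_+$ would remain above $\chi^*$ and increase strictly as $l$ decreases. If it were less than $\chi_*$, then $\chi_+$ would remain below $\chi_*$ and decrease strictly as $l$ increases. Both contradict periodicity. Reversing $l$ gives the same conclusion for $\chi_-$. Since $1/n=\sqrt{\chi_+\chi_-}$, we have (1). Along a maximizing geodesic, $dt/d\tau=(e^y+e^{-y})/(2n)$, where $y$ is its rapidity. So Lemma \ref{level} gives (2) at $\tau=c$.

We now prove compactness. It holds for any $c_0>0$ smaller than the minimum of $\tau$ on $\{t=1\}$. Suppose that the supremum $c_1$ of the admissible values of $c$ is finite. Integrating (2) along maximizing geodesics over $[c_0,c_1)$ shows that $t\le t_1$ on $\{\tau\le c_1\}$, for some $t_1$. The minimum of $\tau$ on the compact slice $\{t=t_1+1\}$ then exceeds $c_1$. So $\{\tau\le c\}$ is compact for some $c>c_1$, a contradiction.

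Integrating \eqref{measure} over $J$ and using (1), we get
\[
\int_Jq_\pm\,dl\le\delta+\frac{3\delta^2}{16\chi^*}\le2\delta,
\]
which is (3). Finally, \eqref{k}, \eqref{L}, \eqref{q}, and the Cauchy-Schwarz inequality give
\[
\chi_\pm|D_\pm\xi|\le C\chi_\pm\xi+\frac{C\chi_\pm}n\Big(|w_\pm||k|+|P_\pm||L|+\av{\mu(v^0\mp v_1)}\Big)\le C(\chi^*\xi+q_\pm).
\]
Since also $\xi^2\le Cq_+$, we conclude that
\[
\sup_J\xi\le\chi^*\int_J\xi\,dl+\int_J\Big|\frac{d\xi}{dl}\Big|dl\le C\Big(\chi^*\int_J\xi^2dl\Big)^{1/2}+C\delta\le C(\chi^*\delta)^{1/2}.\qedhere
\]
\end{proof}

\section{Geodesic completeness: Proof of Theorem \ref{thm2} for $\Lambda=0$}\label{sec:zero}
Let $\Lambda=0$. Proposition \ref{conf} gives
\begin{equation}\label{zero}
\xi\le C/\tau,\qquad t\le4\ln\tau+C\qquad\text{on }\{\tau\ge1\}.
\end{equation}
For a causal geodesic with affine parameter $s$, put $u\eqdef dt/ds=v^0/n$. Since $t\to\infty$ along every future inextendible causal geodesic, it suffices to bound $u$. The next computation is modeled on the Gowdy case; compare \cite{LS1}.

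\begin{lemma}\label{geo}
Along every causal geodesic,
\begin{equation}\label{u1}
(\ln u)'\le\Big(\frac{\mu\xi}u\Big)^2+\frac{2\mu\xi}u .
\end{equation}
If the geodesic is timelike with unit speed and $\zeta=0$, then
\begin{equation}\label{u2}
\frac{du}{ds}+u^2|w_0+\hat vw_1|^2\le\xi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{an} and \eqref{char} give
\[
(\ln u)'=-\frac{3-\hat v^2}4-\big[(1+\hat v^2)\rho-2\hat vm-\kappa\big]
-\frac{\frac12|\zeta|^2+\re(w_0\bar\zeta^2)+2v_1\re(\bar k\zeta)}{(v^0)^2}.
\]
A plasma particle with velocity $v_*$ enters the square bracket with the non-negative weight $(\hat vv_*^0-v_{*1})^2$. The fields $P_\pm$ also contribute a non-negative amount. Hence the bracket is at least $W-(1-\hat v^2)b$, where
\[
W\eqdef\tfrac12\sum_\pm(1\pm\hat v)^2|w_\pm|^2\ge|w_0+\hat vw_1|^2 .
\]
Now $1-\hat v^2=\mu^2/(nu)^2$ and $b\le n^2\xi^2$. If $\zeta=0$ and $\mu=1$, multiplication by $u^2$ gives \eqref{u2}. In general $|\zeta|\le\mu$, and
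\[
\frac{|w_0||\zeta|^2}{(v^0)^2}\le\tfrac12\sum_\pm(1\mp\hat v)(1\pm\hat v)|w_\pm|\le W+\frac{1+\hat v^2}4\le W+\frac{3-\hat v^2}4 .
\]
The term containing $k$ is at most $2|k|\mu/v^0\le2\mu\xi/u$. This proves \eqref{u1}.
\end{proof}

The momenta associated with the symmetry are conserved along geodesics. To estimate $\mu$ we therefore only need to know how fast a direction in the orbit can contract.

\begin{lemma}\label{killing}
Let $\Xi=\Xi^i\partial_{x^i}$, where $(\Xi^1,\Xi^2)$ is a constant Euclidean unit vector. Then $|\Xi|_g\ge C^{-1}(1+\tau)^{-1/2}$.
\end{lemma}

\begin{proof}
The set $\{\tau\le2\}$ is compact, so we consider a point with $\tau>2$ and a maximizing geodesic to it, parametrized by $s\in[0,\tau]$. For $s<\tau$, let $A(s)$ be the shape operator of the normal geodesic congruence from $\Sigma_0$, and let $H=\operatorname{tr}A$. The Raychaudhuri equation gives $dH/ds\le-|A|^2\le-H^2/3$. Since $H$ is finite on $[0,\tau)$, it follows that
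\[
-\frac3{\tau-s}\le H(s)\le\frac3s,\qquad\frac d{ds}(sH)\le\frac3{4s}-s\Big|A-\frac{\mathrm{Id}}{2s}\Big|^2 .
\]
Put $\ell=\ln(\tau/2)$. Integration over $[1,\tau/2]$ and the Cauchy-Schwarz inequality yield
\[
\int_1^{\tau/2}\Big|A-\frac{\mathrm{Id}}{2s}\Big|\,ds\le\big(\ell(\tfrac34\ell+6)\big)^{1/2}\le\tfrac{\sqrt3}2\ell+C.
\]
The field $\Xi$ is orthogonal to the congruence and commutes with its tangent field. Thus $\frac d{ds}\ln|\Xi|_g=g(A\Xi,\Xi)/|\Xi|_g^2$, and at $s=\tau/2$ we get
\[
\ln|\Xi|_g\ge\tfrac{1-\sqrt3}2\,\ell-C\ge-\tfrac12\ell-C.
\]
On the second half of the geodesic we use \eqref{u2}. By Proposition \ref{conf} we have $0<u\le4/s$. So \eqref{zero} gives
\[
\int_{\tau/2}^\tau u^2|w_0+\hat vw_1|^2ds\le\frac C\tau,\qquad\text{and hence}\qquad\int_{\tau/2}^\tau u|w_0+\hat vw_1|\,ds\le C.
\]
By \eqref{metric}, $\frac d{ds}\ln|\Xi|_g\ge u(\frac12-|w_0+\hat vw_1|)$. The lemma follows.
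\end{proof}

We can now finish the proof. Fix a future inextendible causal geodesic $\gamma$. The numbers $g(\dot\gamma,\partial_{x^i})$ are constant, and $|\zeta|=\sup_\Xi g(\dot\gamma,\Xi)/|\Xi|_g$. By Lemma \ref{killing} and \eqref{zero}, at late times
\[
\mu\xi\le C\tau^{-1/2}\le Ce^{-t/8}.
\]
By \eqref{u1}, $(\ln u)'\le Ce^{-t/8}$ whenever $u\ge1$. Thus $u$ is bounded, and the affine length $\int^\infty dt/u$ is infinite. \qed

\section{Cosmic no-hair: Proof of Theorem \ref{thm3}}\label{sec:pos}
Let $\Lambda>0$ and put $\eta\eqdef\Lambda n^2-\frac34$. It suffices to prove all estimates for large $t$. Both barriers equal $2h+O(e^{-h\tau})$, so Proposition \ref{conf} gives
\begin{equation}\label{first}
t=2h\tau+O(1),\qquad\delta(\tau)+|\eta|+|k|^2+|L|^2\le Ce^{-t/2}.
\end{equation}
In particular $\kappa\ge\frac32-Ce^{-t/2}\ge1$. We now repeat the estimates of Sections \ref{sec:fields} and \ref{sec:der}, starting from a flux that decays.

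\subsection{Decay of the energy flux}

\begin{lemma}\label{flux2}
Along every causal curve, and for large $t_1\le t_2\le t_1+1$,
\[
\Big|\int_{t_1}^{t_2}(\hat v\tilde\rho-m)\,dt\Big|\le Ce^{-t_1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{first} we can choose $c$ with $\Sigma_c\subset\{t_1-C\le t<t_1\}$. Let $p$ be a point of the $(t,\theta)$-plane with $t_1\le t(p)\le t_1+1$. Let $\Delta$ be the triangle bounded by $\Sigma_c$ and the two backward light rays from $p$.

Fix $c'\in[c,\tau(p)]$. Since $\partial_ta\ge0$, the integral of $a\,d\theta$ over $\Sigma_{c'}\cap\Delta$ is at most its integral over the two null sides. There $a|d\theta|=|dt|$, so this integral is bounded. By Proposition \ref{conf}(1), $dl$ is comparable to $a\,d\theta$ on $\Sigma_{c'}$, and $\tilde\rho\le C(q_++q_-)$. Proposition \ref{conf}(3) and \eqref{first} therefore give
\begin{equation}\label{slices}
\int_{\Sigma_{c'}\cap\Delta}(\tilde\rho+|\eta|)\,a\,d\theta\le Ce^{-t_1/2}.
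\end{equation}
Along a line of constant $\theta$, the function $\tau$ increases at a rate at least $n$. So $\mathsf t_{c'}(\theta)$ is uniformly Lipschitz in $c'$. Since $\tau(p)-c\le C$, integrating \eqref{slices} in $c'$ gives
\begin{equation}\label{bulk}
\iint_\Delta(\tilde\rho+|\eta|)\,a\,dt\,d\theta\le Ce^{-t_1/2}.
\end{equation}

Consider the one-form $\omega=a(\rho-\frac34)d\theta-m\,dt$. By \eqref{an} and \eqref{energy},
\[
d\omega=-a\big(S+\tfrac34(\kappa-1)\big)dt\wedge d\theta,\qquad S+\tfrac34(\kappa-1)=\eta+O(\tilde\rho).
\]
Also $|m|\le\tilde\rho$. Apply Green's theorem on $\Delta$ and use \eqref{slices} and \eqref{bulk}. The sum of the two integrals $\int(\tilde\rho\mp m)\,dt$ over the null sides is $O(e^{-t_1/2})$. Both are non-negative, so each of them is $O(e^{-t_1/2})$.

Extend the given causal curve vertically down to $\Sigma_c$, and take for $p$ its point at time $t_1$ or $t_2$. Green's theorem on the part of $\Delta$ to the left of the curve shows that the integral of $\omega$ along the curve from $\Sigma_c$ to $p$ is $O(e^{-t_1/2})$. Subtracting the two results, and using \eqref{first} for $\eta$, proves the lemma.
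\end{proof}

\subsection{Decay of the fields and of the velocity support}

\begin{proposition}\label{decay}
We have
\[
M+|w_\pm|\le Ce^{-t/2},\qquad|P_\pm|+|L|+|k|+|\eta|\le Ce^{-3t/4},\qquad\tilde\rho\le Ce^{-t}.
\]
\end{proposition}

\begin{proof}
We first obtain a weaker rate. By \eqref{X}, \eqref{first}, and Lemma \ref{flux2}, along each integral curve of $D_\mp$ we have
\[
X_\pm'\le(-1+G)X_\pm+G,\qquad G\ge0,\qquad\int_t^{t+1}G\le Ce^{-t/4}.
\]
Together with \eqref{first}, this gives $X\le Ce^{-t/4}$. No information on the velocities has been used so far.

Next, \eqref{particle} gives $|\zeta|\le Ce^{-t/4}$ on the supports of the $f_j$, and
\[
y'=-\tfrac12\tanh y-(\hat v\tilde\rho-m)+O(e^{-t/4}).
\]
Put $\tilde y(t)=y(t)-\int_t^\infty(\hat v\tilde\rho-m)$. By Lemma \ref{flux2} the integral converges and is $O(e^{-t/2})$. Hence $\tilde y'=-\frac12\tanh\tilde y+O(e^{-t/4})$. It follows that $\tilde y$ is bounded, and then that $(\sinh\tilde y)'=-\frac12\sinh\tilde y+O(e^{-t/4})$. Therefore $M\le Ce^{-t/4}$.

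Since the $f_j$ are bounded, $\av\psi=O(e^{-3t/4})$ for every smooth $\psi$, and $\av\psi=O(e^{-t})$ if $\psi(0)=0$. Thus $\tilde\rho$, $\kappa-\frac32$, and $D_0\ln n=-\eta+O(\tilde\rho)$ are all $O(e^{-t/2})$. Write $\|\cdot\|$ for the maximum over $\theta$ and over both signs. In the sense of upper derivatives, \eqref{w}--\eqref{L} give
\begin{align*}
\|L\|'&\le(-1+Ce^{-t/4})\|L\|+Ce^{-t},\\
\|P\|'&\le(-1+Ce^{-t/4})\|P\|+2\|L\|\|k\|+Ce^{-t},\\
\|k\|'&\le(-\tfrac32+Ce^{-t/4})\|k\|+\|L\|\|P\|+Ce^{-t},\\
\|w\|'&\le(-\tfrac12+Ce^{-t/4})\|w\|+\|k\|^2+\|P\|^2+Ce^{-t}.
\end{align*}
For $L$ and $k$ we have used the average of the two equations. Integrating in this order proves the stated bounds for $L,P_\pm,k,w_\pm$. Now $\tilde\rho\le Ce^{-3t/4}$, and the equation
\[
\partial_t\eta=-(\tfrac32+2\eta)\eta+O(\tilde\rho)
\]
gives the bound for $\eta$. Finally, \eqref{char} reads $v'=-\frac12v+O(e^{-t/2}|v|+e^{-3t/4})$. So $M\le Ce^{-t/2}$, and then $\tilde\rho\le Ce^{-t}$.
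\end{proof}

All smooth moments of the $f_j$ are now $O(e^{-3t/2})$. This proves the assertions of Theorem \ref{thm3} on $v$ and on $T$.

\subsection{Uniform estimates for the derivatives}
We introduce the rescaled variables
\[
\tilde v=e^{t/2}v,\quad\tilde w_\pm=e^{t/2}w_\pm,\quad(\tilde P_\pm,\tilde L,\tilde k,\tilde\eta)=e^{3t/4}(P_\pm,L,k,\eta),\quad\tilde a=\ln a-\tfrac t2 .
\]
By Proposition \ref{decay} and \eqref{an}, the rescaled fields are bounded, and the supports of the $f_j$ are uniformly bounded in $\tilde v$.

\begin{lemma}\label{uniform}
All derivatives in $(\theta,\tilde v)$ of the rescaled fields and of the $f_j$ are bounded uniformly in time.
\end{lemma}

\begin{proof}
By \eqref{an}, \eqref{k}, and \eqref{L}, the functions $D_1n$, $D_1k$, and $D_1L$ are $O(e^{-t})$. In \eqref{V}, the polynomial $\Phi_\pm$ equals $-U_\pm-(\frac12w_\mp,0)$ plus terms at least quadratic in $U_+,U_-,k,L,\eta$. Also $V_\pm=D_1U_\pm+O(e^{-3t/2})$. Hence
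\[
\|V\|'\le(-1+Ce^{-t/2})\|V\|+Ce^{-3t/2},
\]
so $|D_1U_\pm|\le Ce^{-t}$ and $|D_1\Gamma^\flat|\le Ce^{-t}$.

In \eqref{comm}, the quantities $\kappa-\frac32$, $\rho-\frac34$, and $(\kappa-1)\rho+S$ are $O(e^{-3t/4})$, while $\nabla_v\Gamma=-\frac12\mathrm{Id}+O(e^{-t/2})$. Put $A_1=\sup|Zf_j|$ and $A_2=e^{-t/2}\sup|\nabla_vf_j|$. Then
\[
A_1'\le-\tfrac12A_1+Ce^{-t/4}(A_1+A_2),\qquad A_2'\le Ce^{-t/4}(A_1+A_2).
\]
We have proved
\begin{equation}\label{lip}
|D_1\tilde w_\pm|+|D_1\tilde P_\pm|+|\hat vD_1f_j|\le Ce^{-t/4},\qquad|\nabla_{\tilde v}f_j|\le C.
\end{equation}

Let $\cN$ denote any smooth function of the rescaled fields, of finitely many integrals $\int\psi(t,\tilde v)f_j\,d\tilde v$, and, in the Vlasov equation, of $\tilde v$. We allow $\cN$ and $\psi$ to depend on $t$, provided that they and their derivatives in the other arguments are bounded on the relevant ranges, uniformly in $t$. Substitution in \eqref{an}--\eqref{char} gives
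\begin{gather*}
D_\mp\tilde w_\pm=-\tfrac12(\tilde w_++\tilde w_-)+e^{-t/4}\cN,\qquad D_\mp\tilde P_\pm=-\tfrac14\tilde P_\pm+e^{-t/4}\cN,\\
\partial_t(\tilde L,\tilde k,\tilde\eta,\tilde a)=-(\tfrac14\tilde L,\tfrac34\tilde k,\tfrac34\tilde\eta,0)+e^{-t/4}\cN,\\
\big(\partial_t+\hat vD_1+e^{-t/4}\cN\cdot\nabla_{\tilde v}\big)f_j=0,\qquad D_1=e^{-t/2-\tilde a}\partial_\theta,
\end{gather*}
where $\partial_tf_j$ is taken at fixed $\tilde v$. The linear terms with constant coefficients do not increase the maximum norm.

Let $R_N(t)$ be the largest absolute value of a derivative of order $N$ of these unknowns. Differentiate the system once in $\theta$. The commutator terms are $\partial_\theta\tilde a$ multiplied by $D_1\tilde w_\pm$, $D_1\tilde P_\pm$, or $\hat vD_1f_j$, together with $e^{-t/4}\partial_\theta\cN\cdot\nabla_{\tilde v}f_j$. By \eqref{lip}, each is $O(e^{-t/4}(1+R_1))$, and $\nabla_{\tilde v}f_j$ is already bounded. So $R_1$ is bounded. For $N\ge2$, the derivatives of order $N$ occur linearly, as in the proof of Theorem \ref{thm1}. If $R_1,\dots,R_{N-1}$ are bounded, then $R_N'\le C_Ne^{-t/4}(1+R_N)$. Induction completes the proof.
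\end{proof}

\subsection{Convergence of the geometry}
By Lemma \ref{uniform}, the functions $w_\pm$, $k$, $\eta$, $m$, $\rho-\frac34$, and $\kappa-\frac32$ are $O(e^{-t/2})$ in every $C^N$. We integrate, in this order,
\[
\partial_t\tilde a=\kappa-\tfrac32,\qquad\partial_t\phi=\re w_0,\qquad\partial_tQ=2e^{-2\phi}\im w_0,
\]
and $\partial_t\beta^i\,\partial_{x^i}=2na(\re k\;e_2+\im k\;e_3)$. In the last equation, the coordinate components of $ae_2$ and $ae_3$ are bounded in every $C^N$. Thus $\tilde a,\phi,Q,\beta^i$ converge in every $C^N$ at the rate $e^{-t/2}$. By \eqref{metric}, $e^{-t}\bar g$ converges at the same rate to a smooth Riemannian metric $g_\infty$. The frame components of $nK-\frac12\bar g$ are linear combinations of $\rho-\frac34$ and of the real and imaginary parts of $k$ and $w_0$. This proves \eqref{nohair}.

Causal curves now have coordinate speed $O(e^{-t/2})$. A future inextendible one therefore converges to a point $z_\infty\in\T^3$, and its past at time $t$ lies within distance $Ce^{-t/2}$ of $z_\infty$. Choose affine coordinates $z$ centered at $z_\infty$ in which $g_\infty(z_\infty)=|dz|^2$. Then $g_\infty-|dz|^2=O(e^{-t/2})$ on this past. In the norms defined by $e^t|dz|^2$, each derivative carries an additional factor $e^{-t/2}$. So \eqref{nohair} implies the last assertion of Theorem \ref{thm3}. \qed

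\begin{proof}[Proof of Theorem \ref{thm2} for $\Lambda>0$]
Along a causal geodesic, \eqref{char} gives
\[
v^0(v^0)'=-nK(v,v)+mv^0v_1 .
\]
At late times $K$ is positive definite and $|m|\le Ce^{-t}$. Hence $v^0$ is bounded. Since $n$ is bounded below, the affine length $\int^\infty n\,dt/v^0$ is infinite.
\end{proof}

\appendix
\section{Derivation of the reduced system}
The Einstein equations below are the usual ones in areal coordinates \cite{ARW,AR}, written in different variables. For a symmetric tensor $A$ put $A^\circ=\frac12(A_{22}-A_{33})+iA_{23}$. From \eqref{metric},
\[
nK_{11}=D_0\ln(na),\qquad n(K_{22}+K_{33})=1,\qquad nK^\circ=w_0 .
\]
The Ricci tensor $\bar R$ of a slice satisfies
\[
n^2\bar R_{11}=-2|w_1|^2,\qquad\bar R_{12}=\bar R_{13}=\bar R_{22}+\bar R_{33}=0,\qquad n\bar R^\circ=-\cD_1(w_1/n).
\]
The matter terms are
\begin{gather*}
n^2(T^{00}\mp T^{01})=\av{v^0(v^0\mp v_1)}+\tfrac12|P_\pm|^2+\tfrac12|L|^2,\qquad n^2T^\circ=\tfrac12\av{\zeta^2}-\tfrac12P_+P_-,\\
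n^2(T^{00}-T^{11})=\av{\mu^2}+|L|^2,\qquad n^2(T^{22}+T^{33})=\av{|\zeta|^2}+|L|^2,\\
n^2\big(T^{12}+iT^{13}\mp(T^{02}+iT^{03})\big)=\mp\av{(v^0\mp v_1)\zeta}-L_\mp P_\pm .
\end{gather*}

The Hamiltonian constraint is $D_0\ln(na)=\rho-\frac14$. The momentum constraint in the direction $e_1$ is $D_1\ln n=-m$. The trace over the orbits of the evolution equation for $K$ is $D_0\ln n=D_0\ln(na)+1-\kappa$. These three equations give \eqref{an}. The trace-free part over the orbits is
\[
(\cD_0+\kappa)w_0-\cD_1w_1=k^2+n^2T^\circ.
\]
The definition of $w$ implies $(\cD_0+\kappa-1)w_1=\cD_1w_0$. The sum and the difference of these two equations are \eqref{w}.

If a covector $z_i\,dx^i$ on the orbits has complex frame component $z$, then $(D_\alpha z_i)\,dx^i$ has the component
\begin{equation}\label{rule}
(D_\alpha+i\im w_\alpha+\tfrac12D_\alpha t)z+w_\alpha\bar z .
\end{equation}
The mixed Einstein equations are
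\[
D_\pm\big(e^tK(e_1,\partial_{x^i})\big)=\pm ne^t\,T(e_0\pm e_1,\partial_{x^i}),
\]
and \eqref{rule} turns them into \eqref{k}. The Maxwell equations for the fluxes $e^tE_1$ and $e^tB_1$ through an orbit are \eqref{L}. By \eqref{rule} and $d\sigma^i=\partial_t\beta^i\,dt\wedge d\theta$, the remaining Maxwell equations are
\begin{align*}
(\cD_0+\kappa-\tfrac12)P_1-\cD_1P_0+w_0\bar P_1-w_1\bar P_0&=2ik\im L,\\
(\cD_0+\kappa-\tfrac12)P_0-\cD_1P_1-w_0\bar P_0+w_1\bar P_1&=2k\re L-\av{\varepsilon\zeta}.
\end{align*}
Their sum and difference are \eqref{P}.

The Killing momenta $p_i=g(\dot\gamma,\partial_{x^i})$ of a particle change only through the Lorentz force. With \eqref{rule}, this gives the second line of \eqref{char}. The first line is the equation of motion for $g(\dot\gamma,\partial_\theta)=nav_1+\beta^ip_i$.

\begin{thebibliography}{99}
\bibitem{ARW} H. Andr\'easson, A. D. Rendall, and M. Weaver, \emph{Existence of CMC and constant areal time foliations in $T^2$ symmetric spacetimes with Vlasov matter}, Comm. Partial Differential Equations \textbf{29} (2004).
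\bibitem{AR} H. Andr\'easson and H. Ringstr\"om, \emph{Proof of the cosmic no-hair conjecture in the $\T^3$-Gowdy symmetric Einstein-Vlasov setting}, J. Eur. Math. Soc. \textbf{18} (2016).
\bibitem{BCB} D. Bancel and Y. Choquet-Bruhat, \emph{Existence, uniqueness, and local stability for the Einstein-Maxwell-Boltzmann system}, Comm. Math. Phys. \textbf{33} (1973).
\bibitem{BCIM} B. K. Berger, P. T. Chru\'sciel, J. Isenberg, and V. Moncrief, \emph{Global foliations of vacuum spacetimes with $T^2$ isometry}, Ann. Physics \textbf{260} (1997).
\bibitem{BIL} B. K. Berger, J. Isenberg, and A. Layne, \emph{Stability within $T^2$-symmetric expanding spacetimes}, Ann. Henri Poincar\'e \textbf{21} (2020).
\bibitem{CB} Y. Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.
\bibitem{CHSV} P. Creminelli, O. Hershkovits, L. Senatore, and A. Vasy, \emph{A de Sitter no-hair theorem for 3+1d cosmologies with isometry group forming 2-dimensional orbits}, Adv. Math. \textbf{434} (2023).
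\bibitem{DR} M. Dafermos and A. D. Rendall, \emph{Inextendibility of expanding cosmological models with symmetry}, Classical Quantum Gravity \textbf{22} (2005).
\bibitem{Fr} H. Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. \textbf{107} (1986).
\bibitem{GH} G. W. Gibbons and S. W. Hawking, \emph{Cosmological event horizons, thermodynamics, and particle creation}, Phys. Rev. D \textbf{15} (1977).
\bibitem{GS} R. Glassey and J. Schaeffer, \emph{On the ``one and one-half dimensional'' relativistic Vlasov-Maxwell system}, Math. Methods Appl. Sci. \textbf{13} (1990).
\bibitem{JSW} J. W. Jang, R. M. Strain, and T. K. Wong, \emph{Magnetic confinement for the 2D axisymmetric relativistic Vlasov-Maxwell system in an annulus}, arXiv:2111.04583.
\bibitem{LL} B. Le Floch and P. G. LeFloch, \emph{Stability and instability of torus-symmetric Einstein spacetimes with square-integrable connection}, arXiv:2605.31585.
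\bibitem{LS1} P. G. LeFloch and J. Smulevici, \emph{Weakly regular $T^2$-symmetric spacetimes. The future causal geometry of Gowdy spacetimes}, J. Differential Equations \textbf{260} (2016).
\bibitem{LS2} P. G. LeFloch and J. Smulevici, \emph{Future asymptotics and geodesic completeness of polarized $T^2$-symmetric spacetimes}, Anal. PDE \textbf{9} (2016).
\bibitem{MO} E. Malec and N. \'O Murchadha, \emph{Optical scalars and singularity avoidance in spherical spacetimes}, Phys. Rev. D \textbf{50} (1994).
\bibitem{NNS} T. T. Nguyen, T. V. Nguyen, and W. A. Strauss, \emph{Global magnetic confinement for the 1.5D Vlasov-Maxwell system}, Kinet. Relat. Models \textbf{8} (2015).
\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian Geometry with Applications to Relativity}, Academic Press, 1983, Chapters 10 and 14.
\bibitem{Ra} K. Radermacher, \emph{On the cosmic no-hair conjecture in $T^2$-symmetric non-linear scalar field spacetimes}, preprint, 2017.
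\bibitem{RR} G. Rein and A. D. Rendall, \emph{Global existence of solutions of the spherically symmetric Vlasov-Einstein system with small initial data}, Comm. Math. Phys. \textbf{150} (1992).
\bibitem{Re} A. D. Rendall, \emph{Existence of constant mean curvature foliations in spacetimes with two-dimensional local symmetry}, Comm. Math. Phys. \textbf{189} (1997).
\bibitem{R04} H. Ringstr\"om, \emph{On a wave map equation arising in general relativity}, Comm. Pure Appl. Math. \textbf{57} (2004).
\bibitem{R13} H. Ringstr\"om, \emph{On the $T^3$-Gowdy symmetric Einstein-Maxwell equations}, Ann. Henri Poincar\'e.
\bibitem{Rbook} H. Ringstr\"om, \emph{On the Topology and Future Stability of the Universe}, Oxford University Press, 2013.
\bibitem{R15} H. Ringstr\"om, \emph{Instability of spatially homogeneous solutions in the class of $\T^2$-symmetric solutions to Einstein's vacuum equations}, Comm. Math. Phys. \textbf{334} (2015).
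\bibitem{Sm} J. Smulevici, \emph{Strong cosmic censorship for $T^2$-symmetric spacetimes with cosmological constant and matter}, Ann. Henri Poincar\'e \textbf{9} (2008).
\bibitem{TR} S. B. Tchapnda and A. D. Rendall, \emph{Global existence and asymptotic behaviour in the future for the Einstein-Vlasov system with positive cosmological constant}, Classical Quantum Gravity \textbf{20} (2003).
\end{thebibliography}

\end{document}
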